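# Sine, Airy and Pearcey universality for non-intersecting Brownian bridges with general endpoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** Daems, Kuijlaars and Veys found sine and Airy limits for non-intersecting Brownian bridges with two symmetric starting points and two symmetric ending points, away from two critical times. We treat arbitrary bounded endpoint configurations whose empirical measures converge. The local statistics are sine throughout the bulk. In the absence of outliers they are Airy at every regular edge and Pearcey at every regular cusp. We prove that the outer edge is regular wherever it is curved. For any finite numbers of starting and ending points, we prove that all boundary points except tacnodes are regular.

## 1. Introduction

Let $x_1(t)<\dots<x_n(t)$ be Brownian bridges on $[0,1]$ with variance $1/n$ per unit time, conditioned not to meet. They go from $a_1\le\dots\le a_n$ to $b_1\le\dots\le b_n$; coinciding endpoints are defined by continuity. We always assume that the endpoints lie in a fixed interval $[-L,L]$ and that their empirical measures converge weakly to $\mu_0$ and $\mu_1$.

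The empirical measure at time $t\in(0,1)$ then converges to a measure $\mu_t=\rho(t,x)\,dx$. Put $\Omega=\{(t,x):\rho>0\}$.

### Previous results

If all paths start, or all end, at one point, the model is a deformed GUE. Its sine, Airy and Pearcey limits are well understood [BH, J1, TW, S, CP, NV]. When both ends are non-trivial, the best results I know are the following.

- **Two starting and two ending points.** Daems, Kuijlaars and Veys [DKV] treat $n/2$ paths from $a$ to $b$ and $n/2$ from $-a$ to $-b$, for $ab<1/2$ and non-critical times. Large and critical separations, including the tacnode, are treated in [DK1, DKZ, J2, FV].
- **Finitely many endpoints.** Delvaux and Kuijlaars [DK2] carry out a Riemann–Hilbert analysis when the variance is sufficiently small.
- **Edge.** Huang [H] proves Airy statistics at the outer edge. He assumes that $\mu_1$ has an analytic one-interval density with square-root ends, that the limit shape continues past time 1, and that the endpoints converge at an almost optimal rate.
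- **Bulk.** Aggarwal and Huang [AH] prove sine statistics, allowing a floor and a ceiling. They assume a smooth limit shape without empty regions, and endpoints within $n^{\delta-1}$ of it.
- **Cusp.** Pearcey limits occur in an iterated limit of a model with outliers [AFvM]. I know of no cusp result with macroscopic groups at both ends.

### New results

Throughout, $s=t(1-t)$, and $\mathrm{sc}_s$ is the semicircle law of variance $s$. There is a unique measure $\nu_t$ with $\mu_t=\nu_t\boxplus\mathrm{sc}_s$ (see §2). Put
$$G_t(z)=\int\frac{d\mu_t(x)}{z-x},\qquad \omega_t(z)=z-sG_t(z),$$
using boundary values from the upper half-plane $\mathbb H$ for real $z$.

A *gap* is a component of $\mathbb R\setminus\operatorname{supp}\mu_t$. A *boundary point* is a point $(t_*,x_*)$ with $0<t_*<1$, $x_*\in\operatorname{supp}\mu_{t_*}$ and $\rho(t_*,x_*)=0$. It is *regular* if $\omega_*:=\omega_{t_*}(x_*)$ is not in $\operatorname{supp}\nu_{t_*}$. By §3, a regular point is of one of two kinds, for some $c>0$:

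- an *edge*: $\rho(t_*,x)\sim\frac c\pi|x-x_*|^{1/2}$ on one side, with a gap on the other;
- a *cusp*: $\rho(t_*,x)\sim\frac{\sqrt3\,c}{2\pi}|x-x_*|^{1/3}$ on both sides.

By reflection we only discuss right edges, where the gap lies to the right.

Let $\Gamma\subset\mathbb R^2$ be the support of the monotone coupling of $\mu_0$ and $\mu_1$. Our no-outlier hypothesis is
$$\max_i\operatorname{dist}\big((a_i,b_i),\Gamma\big)\to0.\tag{H}$$
It holds, for example, when $a_i,b_i$ are the $i/n$-quantiles of $\mu_0,\mu_1$. Some such condition is needed, because a single outlier can change the edge statistics [AFvM].

Convergence of a point process will mean convergence of all correlation functions against continuous, compactly supported test functions. The Pearcey process with parameter $\theta$ is the determinantal process with kernel
$$\frac1{(2\pi i)^2}\int_{\mathsf X}d\zeta\int_{i\mathbb R}dw\,\frac{e^{-w^4/4+\theta w^2/2-\eta w+\zeta^4/4-\theta\zeta^2/2+\xi\zeta}}{w-\zeta}.$$
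Here $\mathsf X$ consists of the rays from $\pm e^{i\pi/4}\infty$ to $0$ and from $0$ to $\pm e^{-i\pi/4}\infty$.

**Theorem 1 (bulk).** If $(t_n,\bar x_n)\to(t_*,x_*)\in\Omega$, then the points $n\rho(t_*,x_*)(x_i(t_n)-\bar x_n)$ converge to the sine process. Hypothesis (H) is not needed.

**Theorem 2 (edges and cusps).** Assume (H), and let $(t_*,x_*)$ be regular.

(a) At a right edge there are deterministic $\bar x_n\to x_*$ such that the points $(cn)^{2/3}(x_i(t_*)-\bar x_n)$ converge to the Airy point process. The last particle before the gap has GUE Tracy–Widom fluctuations.

(b) At a cusp, for every $\theta\in\mathbb R$ there are deterministic $(t_n,\bar x_n)\to(t_*,x_*)$ such that the points $(cn)^{3/4}(x_i(t_n)-\bar x_n)$ converge to the Pearcey process with parameter $\theta$.

**Theorem 3 (regularity).**

(a) For arbitrary $\mu_0,\mu_1$, the function $e(t)=\max\operatorname{supp}\mu_t$ is concave. If it is affine on neither $[0,t]$ nor $[t,1]$, then $(t,e(t))$ is a regular edge. Every $(t,e(t))$ with $0<t<1$ is a regular edge if
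$$\int\frac{d\mu_0(y)}{e(0)-y}=\int\frac{d\mu_1(y)}{e(1)-y}=\infty.$$

(b) Suppose $\mu_0$ and $\mu_1$ have finite supports $\hat a_1<\dots<\hat a_p$ and $\hat b_1<\dots<\hat b_q$. Then every boundary point is regular, except for at most $\min(p,q)-1$ *tacnodes*, where a strictly concave edge touches a strictly convex one. There are no tacnodes unless a proper partial sum of the masses of $\mu_0$ equals one of $\mu_1$. Moreover, there is a coupling $(\Pi_{kl})$ of $\mu_0$ and $\mu_1$ such that on $\Omega$ we have $\pi\rho=\operatorname{Im}f$, where
$$\sum_{k,l}\frac{\Pi_{kl}}{(x-tf-\hat a_k)(x+(1-t)f-\hat b_l)}=1.\tag{1}$$

Since no rate of convergence is assumed, the centering in Theorem 2 must depend on $n$. For finitely many endpoints it can be made explicit.

**Theorem 4 (exact centering).** In Theorem 3(b), suppose that all endpoints lie at the atoms, and that each multiplicity is $n$ times the mass plus $O(1)$. Assume (H) and that there is no tacnode; both hold if no proper partial sums coincide. Then Theorem 2(a) holds with $\bar x_n=x_*$, and Theorem 2(b) holds with
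$$t_n=t_*\pm\theta c^{-3/2}n^{-1/2},\qquad \bar x_n=x_*+v_*(t_n-t_*).$$
Here $v_*$ is the slope of the cusp, and the sign is $+$ if the gap is present after time $t_*$.

**Corollary.** In the model of [DKV], let $t_c$ be either critical time, that is, a root of $a^2(1-t)^2+b^2t^2=t(1-t)$. Then the points
$$(1-4a^2b^2)^{1/8}\,(t_c(1-t_c))^{-1/2}\,n^{3/4}\,x_i(t_c)$$
converge to the Pearcey process with $\theta=0$.

We do not treat tacnodes, joint laws at several times, or pointwise convergence of kernels. Outside Theorem 4 we give no rate for $\bar x_n-x_*$, whereas [H] centers at the limiting edge under its stronger hypotheses.

### Method

At a fixed time the model is a GUE matrix plus an independent random source $M_t$. Theorem 1 follows quickly from this. The main difficulty in Theorem 2 is to show that $M_t$ has no eigenvalue near $\omega_*$.

At an edge, such an eigenvalue would let a particle travel a distance $\delta$ into the gap at exponential cost about $\frac23c\delta^{3/2}n$. A comparison of paths shows that the cost is at least $c\delta^{3/2}n$. At a cusp, we use instead that $M_t$ is Lipschitz in $t$, while its spectral gap opens like a square root.

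Several ideas come from earlier work: log-concavity for non-intersecting paths [W], upper tails from the Gibbs property [GH], loop equations for matrix chains [E], and the complex structure of the liquid region [KO, ADPZ].

## 2. Tools

We write $\operatorname{tr}=n^{-1}\operatorname{Tr}$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-C})$ for every $C$. We use four known facts.

**(K1) Matrix model** (see [K, §3]). Let $A=\operatorname{diag}(a_i)$ and $B=U\operatorname{diag}(b_i)U^*$, where the unitary $U$ has density proportional to $e^{n\operatorname{Tr}AB}$ with respect to Haar measure. Let $W_t$ be an independent Hermitian Brownian bridge with $\mathbb E|(W_t)_{ij}|^2=s/n$. Then the paths have the law of the eigenvalues of
$$X_t=M_t+W_t,\qquad M_t=(1-t)A+tB.$$

**(K2) Limit shape** ([GZ, G]; in this form, [H, §§1–3] and [AH, §3]). The empirical measure of $X_t$ converges in probability to a deterministic $\mu_t$. Define $v$ on $\Omega$ by $\rho v=\partial_t\mu_t((x,\infty))$. Then $f=v+i\pi\rho$ is smooth on $\Omega$ and
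$$\partial_tf+f\,\partial_xf=0.\tag2$$

**(K3) Gibbs property and monotonicity** ([CH], [AH, §2.1]). Given everything else, consecutive paths on a time interval are non-intersecting bridges between a floor and a ceiling. Their law is stochastically increasing in the endpoints, the floor and the ceiling.

**(K4) Subordination** [B]. For compactly supported $\nu$, put
$$g(\omega)=\int\frac{d\nu(y)}{\omega-y},\qquad Z(\omega)=\omega+sg(\omega),\qquad \mathcal D=\Big\{\omega\in\mathbb H:\ s\int\frac{d\nu(y)}{|\omega-y|^2}<1\Big\}.$$
Then $Z$ maps $\mathcal D$ conformally onto $\mathbb H$ and extends to a homeomorphism of the closures. Its inverse is $\omega(z)=z-sG(z)$, where $G=g\circ\omega$ is the Stieltjes transform of $\nu\boxplus\mathrm{sc}_s$. The density of this measure is $\operatorname{Im}\omega(x)/(\pi s)$, and $|G|\le s^{-1/2}$. The function $\omega$ is jointly continuous in $(\nu,s,z)$. The gaps are the images under $Z$ of the components of $\{\omega\in\mathbb R\setminus\operatorname{supp}\nu:Z'(\omega)>0\}$.

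Since $|Z'-1|<1$ on $\mathcal D$, we have $\operatorname{Re}\omega'>1/2$ on $\mathbb H$. Also $Z'\ne0$ at non-real points of $\partial\mathcal D$, because $Z'=0$ there would force $(\omega-y)^2>0$ for $\nu$-almost every $y$.

A subscript $t$ on $g,Z,G,\omega$ refers to $\nu=\nu_t$. A subscript $M$ refers to the empirical spectral measure $\nu_M$ of a matrix $M$.

**Lemma 5.** If a real function $\Psi$ of the paths is $K$-Lipschitz for the norm $\sup_t|x(t)|_2$, then
$$\mathbb P(|\Psi-\mathbb E\Psi|>r)\le2e^{-2nr^2/K^2}.$$

*Proof.* For distinct endpoints the law is a Gaussian measure conditioned on a convex set. By Prékopa's theorem, each finite-dimensional marginal has a log-concave density with respect to the Gaussian marginal. By Caffarelli's contraction theorem, it satisfies the same concentration inequality. The Cameron–Martin norm is at least $2\sqrt n\sup_t|x(t)|_2$, which gives the constant. Now refine the time grid and let endpoints merge. ∎

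**Lemma 6.** Let $R(z)=(z-X_t)^{-1}$. W.o.p., both $\operatorname{tr}R(z)$ and $G_{M_t}(z)$ are within $n^{-0.95}$ of $\mathbb E\operatorname{tr}R(z)$ for all $z$ in a given compact subset of $\mathbb H$. The probability bound is locally uniform in $t$.

*Proof.* By Lemma 5, $\operatorname{tr}R$ has sub-Gaussian fluctuations of size $O(1/n)$. By Jensen's inequality, so does $m=\mathbb E[\operatorname{tr}R\mid M_t]$.

Gaussian integration by parts and the Gaussian Poincaré inequality give Pastur's equation $m=g_{M_t}(z-sm)+O(1/n)$. Thus $Z_{M_t}(z-sm)=z+O(1/n)$. Since $\mathcal D=\mathbb H\cap Z^{-1}(\mathbb H)$, it follows that $m=G_{M_t}(z)+O(1/n)$. A net in $z$ finishes the proof. ∎

The map $\nu\mapsto\nu\boxplus\mathrm{sc}_s$ is continuous and injective on the compact set of probability measures on $[-L,L]$. So $\nu_t$ exists and is unique, and $\nu_{M_t}$ lies w.o.p. in any given neighbourhood of it.

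Take a subsequential limit of the expected normalized traces of all words in $A,B$. This gives self-adjoint $\mathsf a,\mathsf b$ of norm at most $L$, in an algebra with a faithful trace $\tau$, such that $\mathsf m_t=(1-t)\mathsf a+t\mathsf b$ has law $\nu_t$. In particular $g_t(\omega)$ is jointly analytic in $(t,\omega)$ off $\operatorname{supp}\nu_t$. With $\omega=\omega_t(z)$,
$$\int\log(z-x)\,d\mu_t(x)=\tau\log(\omega-\mathsf m_t)+\frac{(z-\omega)^2}{2s}.$$
Indeed, the right side is stationary in $\omega$, both sides have $z$-derivative $G_t$, and they agree at infinity. Differentiating in $t$ and taking imaginary parts at $z=x$ gives, on $\Omega$,
$$v=(1-2t)\operatorname{Re}G_t+s\,\tau\big((\mathsf b-\mathsf a)|\omega-\mathsf m_t|^{-2}\big).\tag3$$
The last term has modulus at most $2L$, since $s\tau(|\omega-\mathsf m_t|^{-2})=1$.

**Lemma 7.** Let $h_n$ be analytic and uniformly bounded on the disc $|z-z_0|\le r$, and let $\delta_n\to0$. Suppose that for every $\eta>0$ we have $h_n=O_\eta(\delta_n)$ on some curve, possibly depending on $n$, from $|z-z_0|\le\eta$ to the boundary of the disc. Then for every $\kappa<1$ we have $h_n=O(\delta_n^\kappa)$ on a neighbourhood of $z_0$ depending only on $r$ and $\kappa$.

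*Proof.* Remove the curve from the disc. By Beurling's estimate, the outer circle has harmonic measure $O(\sqrt{\eta/r})$ from points with $|z-z_0|\le\eta$. Choose $\eta$ small and apply the two-constants theorem. ∎

## 3. Geometry at a regular point

At a regular point, $Z=Z_{t_*}$ is analytic near $\omega_*$, and $Z'(\omega_*)=0$ by (K4). Also
$$Z'''(\omega_*)=-6s\int(\omega_*-y)^{-4}d\nu_{t_*}(y)<0.$$
So, up to reflection, there is $c>0$ with
$$Z(\omega)-x_*\sim\Big(\frac{\omega-\omega_*}{sc}\Big)^2\qquad\text{or}\qquad Z(\omega)-x_*\sim-\Big(\frac{\omega-\omega_*}{sc}\Big)^3.\tag4$$
These are the right edge and the cusp of §1.

**Lemma 8.** (a) A right edge lies on an analytic curve $x=e(t)$ of right edges, and $e''(t_*)=-c^2/2$.

(b) At a cusp, $\partial_tZ_t'(\omega_*)=\pm1/s$. Moreover $v_*:=\partial_tZ_t(\omega_*)$ is the limit of $v$ at the cusp.

*Proof.* (a) Let $e(t)$ be the critical value of $Z_t$ near $\omega_*$. Then $\omega_t(x)$ is a real power series in $t-t_*$ and $\sqrt{x-e(t)}$. Hence $\operatorname{Re}\omega$ and $(\operatorname{Im}\omega)^2$ extend analytically from $\Omega$ across the curve. So do $r=\pi^2\rho^2$ and, by (3), $v$.

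Equation (2) reads $r_t+vr_x+2rv_x=0$ and $v_t+vv_x=r_x/2$. On the curve $r=0$, the first equation gives $v=e'$. The second then gives $e''=r_x/2=-c^2/2$.

(b) Put $\zeta=\omega-\omega_*$. By (3), $f$ is an analytic function of $(t,\omega,\bar\omega)$. At $t=t_*$ write
$$f=f_0+P\zeta+Q\bar\zeta+O(|\zeta|^2),\qquad \partial_tZ=z_0+z_1\zeta+O(\zeta^2).$$
All coefficients are real, and $P-Q=1/s$.

For $\mathcal L=\partial_t+f\partial_x$ we have $\mathcal L\omega=(f-\partial_tZ(\omega))/Z'(\omega)$. The same formula holds with $\bar\omega$ in place of $\omega$. Let $x\downarrow x_*$, so that $\zeta=\epsilon j+O(\epsilon^2)$ with $j=e^{i\pi/3}$ and $\epsilon\downarrow0$.

At order $\epsilon^{-2}$, the equation $\mathcal Lf=0$ gives $(f_0-z_0)(Pj^{-2}+Qj^2)=0$. As $P\ne Q$, this forces $f_0=z_0$. At order $\epsilon^{-1}$ it then gives
$$P(P-z_1)\bar j-2PQ+Q(Q-z_1)j=0.$$
The imaginary part gives $z_1=P+Q$, and the real part then gives $PQ=0$. Hence $z_1=\pm1/s$. ∎

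## 4. The paths next to a gap

For a *level* $h\in[0,1]$ and $0\le t\le1$, put
$$[\ell(t),u(t)]=\{x:\ \mu_t((-\infty,x))\le h\le\mu_t((-\infty,x])\}.$$
Thus $\ell=-\infty$ for $h=0$ and $u=+\infty$ for $h=1$. Statements about infinite functions are to be omitted below. Every gap is $(\ell(t),u(t))$ for some level.

**Lemma 9.** (a) The functions $\ell,u$ are continuous. On each component of $\{t:\ell(t)<u(t)\}$, $\ell$ is concave and $u$ is convex. Consequently each such component contains $0$ or $1$.

(b) Under (H) there is a deterministic $k=k_n$ with $\mathbb E\|x_k-\ell\|_\infty\to0$ and $\mathbb E\|x_{k+1}-u\|_\infty\to0$. In particular, a compact subset of a gap contains a particle with exponentially small probability.

*Proof.* By (K1) and Weyl's inequality, $\mathbb E|x_i(t)-x_i(t')|^4\le C|t-t'|^2$. So the means $\mathbb Ex_i$ are uniformly Hölder. By Kolmogorov's criterion and Lemma 5, $\mathbb E\|x_i-\mathbb Ex_i\|_\infty\to0$ uniformly in $i$.

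Call $\psi$ a *limit path* of level $h$ if it is a subsequential limit of $\mathbb Ex_k$ with $k/n\to h$. Then $\ell\le\psi\le u$. Limit paths of levels $h'\uparrow h$ converge pointwise to $\ell$. Hence $\ell$ is Hölder, and a diagonal argument gives $k^-$ with $k^-/n\to h$ and $\mathbb Ex_{k^-}\to\ell$. Similarly there is $k^+>k^-$ for $u$.

We claim that a limit path $\psi$ is locally concave on $\{\psi<u\}$. Take a time interval on which $\max\psi<\min u$. Resample there the $m=\lceil\epsilon n\rceil$ paths $x_k,\dots,x_{k+m-1}$. Their ceiling is at least $u-o(1)$ with probability tending to 1. If $h=1$, resample all paths from $x_k$ upward; there is then no ceiling.

Remove the floor and lower all endpoints to those of $x_k$. By (K3) this lowers the paths. Without the ceiling, the new paths stay within $O(\sqrt\epsilon)$ of the chord with probability tending to 1, by (K1). So for small $\epsilon$ the ceiling has no effect in the limit. Letting $\epsilon\to0$ shows that $\psi$ lies above its chord, which proves the claim.

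Symmetrically, $\psi$ is locally convex on $\{\psi>\ell\}$. Taking $\psi=\ell$ and $\psi=u$ gives (a), since a positive convex function cannot vanish at both ends of an interval.

For (b), put $\mathbf l=(\ell(0),\ell(1))$ and $\mathbf u=(u(0),u(1))$. Every point of $\Gamma$ is coordinatewise at most $\mathbf l$ or at least $\mathbf u$. By (H), the pairs $(a_i,b_i)$ with $k^-\le i\le k^+$ are therefore within $o(1)$ of $\{\mathbf l,\mathbf u\}$. Choose $k$ in this range with $(a_k,b_k)\to\mathbf l$ and $(a_{k+1},b_{k+1})\to\mathbf u$. For $h=0$ or $1$, take $k=0$ or $n$.

A limit path $\psi$ of $x_k$ equals $\ell$ at times 0 and 1. On a component of $\{\psi>\ell\}$, the difference $\psi-\ell$ is convex and vanishes at both ends, which is impossible. So $\psi=\ell$. The argument for $x_{k+1}$ is the same. The last assertion follows from Lemma 5. ∎

**Lemma 10.** Assume (H). Let $(t_*,x_*)$ be a right edge, and take $k$ as in Lemma 9. For all sufficiently small $\delta>0$,
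$$\limsup_n\frac1n\log\mathbb P\big(x_k(t_*)\ge x_*+\delta\big)\le-c\,\delta^{3/2}.$$

*Proof.* By continuity, $\ell=e$ near $t_*$. Define $\sigma$ by $\sigma^{-3/2}=3c/4$, and put $T=2\sigma^2$. Consider $n$ non-intersecting bridges from 0 to 0 on $[t_*-T,t_*+T]$. At time $t_*$ they are $\sigma$ times a GUE spectrum with limiting support $[-2,2]$. Their limiting upper edge is $\sqrt{2(T^2-(t-t_*)^2)/T}$, with second derivative $-(3c/4)^2/2$ at $t_*$.

Add an affine function so that this edge, now called $\hat e$, is tangent to $e$ at $t_*$. By Lemma 8(a) there is a fixed closed interval $J$ around $t_*$ on which $\hat e\ge e$, strictly at the endpoints.

Given $\eta\in(0,\delta/2)$, raise the comparison paths by $2\eta$ and call them $y_1<\dots<y_n$. Let $m=\lceil\epsilon n\rceil$. For small $\epsilon$, the event
$$\mathcal Y=\{y_{n-m}\ge\hat e+\eta\text{ on }J\}$$
has probability at least $1/2$ for large $n$.

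Let $\mathcal X$ be the event that $x_k\le\hat e$ at both ends of $J$ and $x_{k-m}\le\hat e+\eta$ on $J$. By Lemmas 5 and 9, the first condition fails with probability $O(e^{-c_1n})$, where $c_1>0$ does not depend on $\delta,\eta,\epsilon$. If the second condition fails, then
$$\Psi=\max_J\Big(\frac1m\sum_{k-m<i\le k}x_i-\hat e\Big)>\eta.$$
Here $\mathbb E\Psi\le o(1)$ and $\Psi$ is $m^{-1/2}$-Lipschitz. So this has probability at most $2e^{-\epsilon\eta^2n^2}$ for large $n$.

On $\mathcal X$ and $\mathcal Y$, the endpoints, floor and ceiling of $x_{k-m+1},\dots,x_k$ on $J$ lie below those of $y_{n-m+1},\dots,y_n$. By (K3),
$$\mathbb P(x_k(t_*)\ge x_*+\delta)\le\mathbb P(\mathcal X^c)+2\,\mathbb P(y_n(t_*)\ge x_*+\delta).$$
The largest GUE eigenvalue exceeds $2+r$ with exponential rate $\int_2^{2+r}\sqrt{y^2-4}\,dy\ge\frac43r^{3/2}$ [AGZ, §2.6]. So the last probability has rate at least $c(\delta-2\eta)^{3/2}$. Take $c\delta^{3/2}<c_1$ and let $\eta\to0$. ∎

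## 5. A spectral gap for the source

Call $\lambda\in\mathbb R$ *excluded at time $t$* if some fixed neighbourhood of $\lambda$ contains no eigenvalue of $M_t$ w.o.p.

**Lemma 11.** Let $x'\le x$ lie in the same gap of $\mu_t$, and put
$$I=\frac{(x-sG_t(x')-\lambda)^2}{2s}+\int_{x'}^x\big(G_t(x')-G_t(y)\big)\,dy.$$
If $\lambda$ is not excluded at time $t$, then for every $r>0$
$$\limsup_n\frac1n\log\mathbb P\big(\operatorname{dist}(x,\operatorname{spec}X_t)<r\big)\ge-I.$$

*Proof.* By a diagonal argument there are, along a subsequence, events of probability $e^{-o(n)}$ on which $\nu_{M_t}\to\nu_t$ and $M_t$ has an eigenvalue $\lambda_n\to\lambda$. Condition on such an $M_t$.

Take the corresponding eigenvector as basis vector number 0. Condition also on the complementary minor of $X_t$, and diagonalize it. By interlacing, we may assume that the empirical measure of its eigenvalues $\xi_j$ tends to $\mu_t$. The remaining entries are independent: $X_{00}\sim N(\lambda_n,s/n)$, and the $X_{j0}$ are centered complex Gaussians of variance $s/n$.

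Let $J$ index the $\xi_j$ in a fixed bounded neighbourhood of $\operatorname{supp}\mu_t$ at positive distance from $[x',x]$. It omits only $o(n)$ indices. Define a new law $\mathbb Q$ by two changes:

- move the mean of $X_{00}$ to $x-sG_t(x')$;
- for $j\in J$, multiply the variance of $X_{j0}$ by $r_j=(x-\xi_j)/(x'-\xi_j)>0$.

The relative entropy of $\mathbb Q$ is
$$H=\frac{n(x-sG_t(x')-\lambda_n)^2}{2s}+\sum_{j\in J}(r_j-1-\log r_j)=n(I+o(1)).$$

Define a vector $\phi$ by $\phi_0=1$, $\phi_j=X_{j0}/(x-\xi_j)$ for $j\in J$, and $\phi_j=0$ otherwise. The coordinates of $(X_t-x)\phi$ in $J$ vanish. Coordinate 0 equals
$$X_{00}-x+\sum_{j\in J}\frac{|X_{j0}|^2}{x-\xi_j},$$
which tends to 0 in $\mathbb Q$-probability by the law of large numbers. The other coordinates have squared norm $\sum_{j\notin J}|X_{j0}|^2\to0$.

So the event $\mathcal A$ that $X_t$ has an eigenvalue within $r$ of $x$ satisfies $\mathbb Q(\mathcal A)\to1$. The entropy inequality $\log\mathbb P(\mathcal A)\ge-(H+\log2)/\mathbb Q(\mathcal A)$, applied to the conditional law, finishes the proof. ∎

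**Proposition 12.** Assume (H). If $x$ lies in a gap of $\mu_t$, or $(t,x)$ is a regular boundary point, then $\omega_t(x)$ is excluded at time $t$.

*Proof. Gap.* Take $x'=x$ and $\lambda=\omega_t(x)$. Then $I=0$. If $\lambda$ were not excluded, Lemma 11 would contradict Lemma 9(b).

*Edge.* Suppose $\lambda=\omega_*$ is not excluded. Take $x=x_*+\delta$ and $r=\delta/10$, and let $x'\downarrow x_*$. By (4),
$$I\to\frac1s\int_{x_*}^{x_*+\delta}(\omega_{t_*}(y)-\omega_*)\,dy=\Big(\frac23+o(1)\Big)c\,\delta^{3/2}\qquad(\delta\to0).$$
A particle within $r$ of $x$ requires $x_k\ge x_*+0.9\delta$ or $x_{k+1}\le x_*+1.1\delta$. By Lemmas 5 and 9, the second event has a positive exponential rate independent of small $\delta$. By Lemma 10, the first has rate at least $0.9^{3/2}c\delta^{3/2}$. Since $0.9^{3/2}>2/3$, this contradicts Lemma 11.

*Cusp.* By Lemma 8(b), for $t$ on one side of $t_*$,
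$$Z_t'(\omega)=\frac{|t-t_*|}{s}+O\big(|\omega-\omega_*|^2+|t-t_*|^2\big).$$
Fix such a $t$ so close to $t_*$ that $Z_t'>0$ on the interval $|\omega-\omega_*|\le(2L+1)|t-t_*|$. By (K4), $Z_t$ maps this interval into a gap. By the first case and compactness, $M_t$ has no eigenvalue in the interval w.o.p. Since $\|M_t-M_{t_*}\|\le2L|t-t_*|$, the matrix $M_{t_*}$ then has no eigenvalue within $|t-t_*|$ of $\omega_*$. ∎

## 6. Proof of Theorems 1 and 2

The next lemma is the standard analysis of a deformed GUE; compare [J1, S, CP]. We include a proof under exactly the hypotheses we need.

**Lemma 13.** Let $N_n$ be deterministic Hermitian matrices with $\|N_n\|\le L$ and $\nu_{N_n}\to\nu_{t_*}$. Let $(t_n,\bar x_n)\to(t_*,x_*)$, and write $Z_n=Z_{N_n}$ and $\omega_n=\omega_{N_n}$. At a regular point, assume that $N_n$ has no eigenvalue in a fixed neighbourhood of $\omega_*$. Center the eigenvalues of $N_n+W_{t_n}$ at $\bar x_n$, and scale them as in Theorems 1 and 2.

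(i) If $(t_*,x_*)\in\Omega$, they converge to the sine process.

(ii) At a right edge, let $\omega^\circ$ be the zero of $Z_n'$ near $\omega_*$. If $Z_n(\omega^\circ)=\bar x_n+o(n^{-2/3})$, they converge to the Airy process. Their one-point function is $O(e^{-\xi})$ for $0\le\xi\le rn^{2/3}$, for some $r>0$.

(iii) At a cusp, let $\omega^\circ$ be the zero of $Z_n''$ near $\omega_*$. If $Z_n(\omega^\circ)=\bar x_n+o(n^{-3/4})$ and $sc^{3/2}n^{1/2}Z_n'(\omega^\circ)\to\theta$, they converge to the Pearcey process with parameter $\theta$.

*Proof.* The eigenvalues are determinantal with kernel [BH, J1]
$$K(x,y)=\frac n{(2\pi i)^2s}\oint d\zeta\int dw\,\frac{e^{n(S_y(w)-S_x(\zeta))}}{w-\zeta},\qquad S_x(w)=\frac{(w-x)^2}{2s}+\operatorname{tr}\log(w-N_n).$$
Here $\zeta$ encircles the spectrum, and $w$ runs up a vertical line to the right of that contour. Put $S=S_{\bar x_n}$, so that $S'=(Z_n-\bar x_n)/s$. In case (i), put $\omega^\circ=\omega_n(\bar x_n)$. After a conjugation of the kernel, the exponent is
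$$n(S(w)-S(\zeta))-\frac ns\big[(y-\bar x_n)(w-\operatorname{Re}\omega^\circ)-(x-\bar x_n)(\zeta-\operatorname{Re}\omega^\circ)\big].$$

For $\zeta$ take the curve $\omega_n(\mathbb R)$ together with its mirror image; their portions on the real axis cancel. What remains is bounded and lies on an algebraic curve of degree at most $2n$, so it has length $O(n)$. For $w$ take the vertical line through $\omega^\circ$. Along these contours,
$$d\operatorname{Re}S(\omega_n(x'))=\frac{x'-\bar x_n}{s}\,d\operatorname{Re}\omega_n(x'),\qquad \frac{\partial\operatorname{Re}S(w)}{\partial\operatorname{Im}w}=-\frac{\operatorname{Im}w}s\big(1-s\operatorname{tr}|w-N_n|^{-2}\big).$$
We have $\operatorname{Re}\omega_n'\ge1/2$, and the last bracket and its limit increase strictly with $|\operatorname{Im}w|$. So these are contours of ascent and descent, uniformly in $n$. Their parts outside fixed neighbourhoods of $\omega^\circ$ and $\overline{\omega^\circ}$ contribute exponentially little.

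In case (i), the contours cross transversally at two non-degenerate saddle points. The double integral therefore contributes $O(n^{1/2})$, which is negligible on the scale $n$. Moving the $w$-line produced the residue term
$$\frac n{2\pi is}\int_{\overline{\omega^\circ}}^{\omega^\circ}e^{n(x-y)(\zeta-\operatorname{Re}\omega^\circ)/s}d\zeta=\frac{\sin\big(n(x-y)\operatorname{Im}\omega^\circ/s\big)}{\pi(x-y)}.$$
Since $\operatorname{Im}\omega^\circ/s\to\pi\rho(t_*,x_*)$, this proves (i).

In cases (ii) and (iii), $S-S(\omega^\circ)$ converges uniformly on a fixed disc. By (4), the limit has a zero of order 3 or 4 at $\omega_*$. Inside the disc, deform each contour within its sector of ascent or descent so that it leaves $\omega^\circ$ along rays. In (ii) use the angles $\pm2\pi/3$ for $\zeta$ and $\pm\pi/3$ for $w$. In (iii) use $\mathsf X$ and the vertical line. The $w$-contour passes between closed loops of the $\zeta$-contour, so there is no residue term.

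Rescale both variables around $\omega^\circ$, by $sc^{2/3}n^{-1/3}$ in (ii) and by $sc^{3/4}n^{-1/4}$ in (iii). Then $n(S-S(\omega^\circ))$ tends to $w^3/3$ or to $-w^4/4+\theta w^2/2$. Dominated convergence gives the double-integral forms of the Airy and Pearcey kernels, locally uniformly.

For the bound in (ii), move the tip of the left $\zeta$-loop one rescaled unit to the left. All loops on the left then gain a factor $e^{-\xi}$. Loops on the right lie a fixed distance away and remain exponentially small in $n$ if $r$ is small. ∎

**Proof of Theorem 1.** There are events of overwhelming probability, determined by $U$, on which $\nu_{M_{t_n}}\to\nu_{t_*}$ uniformly. Lemma 13(i) applies to every sequence of sources chosen from these events. So the conditional correlation functions converge uniformly over the events. The complements contribute $o(1)$, because a $j$-point statistic is $O(n^j)$. ∎

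**Proof of Theorem 2.** By Proposition 12 there is $r>0$ such that the event
$$\mathcal G=\{\operatorname{dist}(\omega_*,\operatorname{spec}M_{t_*})\ge3r\}$$
holds w.o.p. For $t$ near $t_*$ and $|\omega-\omega_*|\le r$, define the deterministic functions
$$\bar g_{n,t}(\omega)=\mathbb E[g_{M_t}(\omega)\mid\mathcal G],\qquad \bar Z_{n,t}(\omega)=\omega+s\bar g_{n,t}(\omega).$$
They are jointly analytic and bounded, and they converge to $g_t$ and $Z_t$.

Let $t_n\to t_*$ be deterministic. Consider the deterministic curve
$$\omega=z-s\,\mathbb E\operatorname{tr}R(z),\qquad z=x_*+iy,\quad \eta\le y\le r,$$
at time $t_n$. For small $\eta$ and large $n$, it starts as close to $\omega_*$ as we wish, and it reaches $|\omega-\omega_*|=r$.

By Lemma 6 and the identity $g_M(z-sG_M(z))=G_M(z)$, we have w.o.p. $g_{M_{t_n}}(\omega)=\mathbb E\operatorname{tr}R(z)+O(n^{-0.95})$ on this curve. Taking expectations gives the same estimate for $\bar g_{n,t_n}$. Lemma 7 now shows that, w.o.p.,
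$$g_{M_{t_n}}-\bar g_{n,t_n}=O(n^{-0.8})\quad\text{on a fixed neighbourhood of }\omega_*.\tag5$$

At an edge, let $t_n=t_*$ and let $\bar x_n$ be the critical value of $\bar Z_{n,t_*}$.

At a cusp, consider the slope of $\bar Z_{n,t}$ at its inflection point. By Lemma 8(b), its limit changes sign at $t_*$. So we can choose $t_n\to t_*$ at which this slope equals $\theta/(sc^{3/2}n^{1/2})$. Let $\bar x_n$ be the value of $\bar Z_{n,t_n}$ at the inflection point.

Since $0.8>3/4$, (5) and Cauchy's estimates give the hypotheses of Lemma 13 w.o.p. We conclude as for Theorem 1. The Tracy–Widom statement follows from Lemma 9(b) and the tail bound in Lemma 13(ii). ∎

## 7. A factorization, and the outer edge

**Lemma 14.** Let $\alpha,\beta$ and $z=(1-t)\alpha+t\beta$ be non-real. Put $P=(\alpha-A)^{-1}$, $Q=(\beta-B)^{-1}$, $R=(z-X_t)^{-1}$, and
$$\Delta=1-\operatorname{tr}PQ-(1-t\operatorname{tr}PR)\big(1-(1-t)\operatorname{tr}RQ\big).$$
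Then $\mathbb E|\Delta|^2=O(n^{-2})$, locally uniformly in the parameters.

*Proof.* Write $X=X_t$ and $T=\operatorname{tr}RQP$. The joint density of $(U,X)$ is proportional to
$$\exp n\operatorname{Tr}\Big(-\frac{X^2}{2s}+\frac{XA}t+\frac{XB}{1-t}\Big).$$
Integration by parts in $X$ shows that
$$D_1=\operatorname{tr}\big((X-M_t)RQP\big)-sT\operatorname{tr}R$$
has mean zero.

Next fix $X$ and integrate $(RQPR)_{ij}$ by parts along the complexified rotation $\delta B=[E_{ij},B]$, where $E_{ij}$ is a matrix unit. Sum over $i,j$, using $\delta Q=[E_{ij},Q]$ and $R[B,X]R=[B,R]$. This shows that
$$D_2=\operatorname{tr}([B,R]QP)-(1-t)(\operatorname{tr}RQ\operatorname{tr}PR-T\operatorname{tr}R)$$
has mean zero.

Repeat each integration by parts with the extra factor $\overline{D_j}$. The terms in which the derivative falls on this factor are $n^{-2}$ times products of normalized traces of bounded matrices. Hence $\mathbb E|D_j|^2=O(n^{-2})$.

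Finally, the identities $XR=zR-1$, $PA=\alpha P-1$ and $BQ=\beta Q-1$ give $D_1+tD_2=\Delta$. ∎

Fix a countable dense set $\mathcal T\subset(0,1)$. By Borel–Cantelli and Cauchy's estimates, every subsequence has a further subsequence along which the following hold almost surely for all $t\in\mathcal T$:

- $\Delta=O(n^{-0.95})$ locally uniformly;
- the estimates of Lemma 6;
- under (H), the exclusions of Proposition 12.

Call such a sequence of realizations *typical*.

Along a typical sequence, $\operatorname{tr}\varphi(A)\psi(B)=\int\varphi(a)\psi(b)\,d\Pi_n$ defines a probability measure $\Pi_n$. The same holds for the pairs $(A,X_t)$ and $(X_t,B)$. Passing to weak limits gives a coupling $\Pi$ of $\mu_0,\mu_1$ and, for $t\in\mathcal T$, the identity
$$1-F(\alpha,\beta)=\big(1-t\Phi_0(\alpha,z)\big)\big(1-(1-t)\Phi_1(z,\beta)\big),\qquad F=\int\frac{d\Pi(a,b)}{(\alpha-a)(\beta-b)}.\tag6$$
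Here $\Phi_0$ and $\Phi_1$ are the same transforms of couplings of $(\mu_0,\mu_t)$ and $(\mu_t,\mu_1)$. From now on we write
$$\alpha=z-tw,\qquad\beta=z+(1-t)w.$$

We will use the following test for regularity.

**Lemma 15.** Suppose that for $z\in\mathbb H$ near $x_*$ we have $G_{t_*}(z)=h(z)+\zeta$ and $z=x_*+\chi(\zeta)$, where $\zeta\to0$ as $z\to x_*$. Suppose $h$ and $\chi$ are real analytic at $x_*$ and $0$, with $\chi(0)=\chi'(0)=0$. Then $(t_*,x_*)$ is a regular boundary point.

*Proof.* The function $\omega=z-sG=\omega_*-s\zeta+O(\zeta^2)$ is a real-analytic local coordinate. So $g_{t_*}(\omega)=G$ continues analytically to $\omega_*$ and is real on the real axis. By Stieltjes inversion, $\nu_{t_*}$ has no mass near $\omega_*$. Finally, $Z'(\omega_*)=0$. ∎

**Proof of Theorem 3(a).** Concavity is Lemma 9(a) with $h=1$.

Let $z$ be large and real. The logarithm of the first factor in (6) is analytic for $\operatorname{Re}w\le0$ and equals $G_t(z)/w+O(w^{-2})$ at infinity. The logarithm of the second is analytic for $\operatorname{Re}w\ge0$ and equals $-G_t(z)/w+O(w^{-2})$. Closing contours in these half-planes gives
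$$G_t(z)=-\frac1{2\pi i}\int_{i\mathbb R}\log\big(1-F(z-tw,\,z+(1-t)w)\big)\,dw.\tag7$$
By continuity this holds for all $t\in(0,1)$.

In the open quadrant $\alpha>e(0)$, $\beta>e(1)$, the function $F$ is strictly decreasing in each variable and has positive definite Hessian. Let $\mathcal C$ be the closed convex set $\{F\le1\}$ in the closed quadrant, and put
$$e^*(t)=\inf_{\mathcal C}\big((1-t)\alpha+t\beta\big).$$
This function is continuous and concave, and it equals $e$ at $t=0$ and $t=1$.

If $z>e^*(t)$, some real $w_0$ gives a point of the open quadrant with $F<1$. Since $|F(\alpha,\beta)|\le F(\operatorname{Re}\alpha,\operatorname{Re}\beta)$, shifting the contour in (7) to $w_0+i\mathbb R$ continues $G_t$ real-analytically to $(e^*(t),\infty)$. Hence $e\le e^*$.

Suppose a minimizer for $t$ lies in the open quadrant, and let it correspond to $w=w_0$. There $1-F$ vanishes to exactly second order in $w$ and increases in $z$. By Weierstrass preparation,
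$$1-F=V(z,w)\big(D(z)-(w-w_0(z))^2\big),$$
with real-analytic functions satisfying $V>0$, $D(e^*(t))=0$ and $D'>0$. Elsewhere on $w_0+i\mathbb R$ we have $|F|<1$.

The integral $\int_{-r}^r\log(D+y^2)\,dy$ equals $2\pi\sqrt D$ plus a function analytic at $D=0$. So (7) gives $G_t=h-\sqrt D$ with $h$ real analytic. By Lemma 15, $e(t)=e^*(t)$ and this point is a regular edge.

Next we show that $e=e^*$ everywhere. On a component of $\{e<e^*\}$, every minimizer lies on a side of the quadrant. Each side offers at most one candidate, the point of $\mathcal C$ on it nearest the corner. Two distinct candidates cannot both minimize, since their midpoint would be an interior minimizer. So $e^*$ is affine on the component. It equals the concave function $e$ at both ends, which contradicts $e<e^*$.

If a minimizer for $t$ has $\alpha=e(0)$, then the concave function $e$ lies below an affine function and agrees with it at $0$ and $t$. So $e$ is affine on $[0,t]$. Similarly, $\beta=e(1)$ makes $e$ affine on $[t,1]$. This proves the first criterion. If the two integrals diverge, then $F=\infty$ on both sides of the quadrant, so all minimizers are interior. ∎

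## 8. Finitely many endpoints

### Proof of Theorem 3(b)

**Step 1: the map $f:\Omega\to\mathbb H$ is proper.** For small $t$, the measure $\nu_t$ gives the mass $m_k$ of $\hat a_k$ to the $2Lt$-neighbourhood of $\hat a_k$. For $(t,x)\in\Omega$ we have $s\int|\omega-y|^{-2}d\nu_t=1$. Hence $|\omega-\hat a_k|\asymp\sqrt t$ for some $k$, and
$$|G_t(x)|\sim \frac{m_k}{|\omega-\hat a_k|}\to\infty.$$
By (3), $|f|\to\infty$ uniformly as $t\to0$, and likewise as $t\to1$. Since $\rho$ is continuous and $\Omega$ is bounded, $f$ is proper. Also by (3), $f$ is bounded when $t$ stays away from 0 and 1.

**Step 2: an algebraic curve.** Call a function on $\Omega$ holomorphic if it is annihilated by $\partial_t+f\partial_x$. This makes $\Omega$ a Riemann surface: by (2), the function $x+(t_0-t)f$ is a chart near the slice $t=t_0$.

The functions $f$ and $\alpha=x-tf$ are holomorphic. They embed $\Omega$ in $\mathbb C^2$, since $t=-\operatorname{Im}\alpha/\operatorname{Im}f$ and $x=\alpha+tf$. By Step 1, $f$ has a finite degree $d$. Put
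$$\mathcal P(\alpha,w)=\prod_{P\in f^{-1}(w)}(\alpha-\alpha(P)),$$
counting multiplicities.

We have $|\operatorname{Im}\alpha(P)|\le\operatorname{Im}w$ and $|\alpha(P)|\le C+|w|$. By Schwarz reflection and Liouville's theorem, $\mathcal P$ is a real polynomial. It has no repeated factor, and its zero set is smooth for non-real $w$.

For real $w$, all roots $\alpha$ are real. Their Puiseux series therefore contain no fractional powers. So near each real $w_0$ the roots are $d$ distinct real-analytic functions $\alpha_j(w)$.

**Step 3: boundary points.** As $w\to w_0\in\mathbb R$ along the branch $\alpha_j$, the corresponding point of $\Omega$ tends to
$$t_*=-\alpha_j'(w_0),\qquad x_*=\alpha_j(w_0)+t_*w_0.$$
By Step 1, $0<t_*<1$. We say that the branch $(j,w_0)$ *ends* at $(t_*,x_*)$. Conversely, since $f$ is locally bounded, every sequence in $\Omega$ tending to a boundary point has a subsequence on a branch ending there.

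Let $z(w)=\alpha_j(w)+t_*w$, and let $m\ge2$ be the order of the zero of $z-x_*$ at $w_0$. It is finite, because otherwise $(t_*,x_*)$ would lie in $\Omega$. For $w\in\mathbb H$, the corresponding point of $\Omega$ has time $t_*$ exactly when $z(w)$ is real, and it is then $(t_*,z(w))$.

Near $w_0$ these $w$ form $m-1$ curves, each covering one side of $x_*$. As $(\alpha,f)$ is single-valued, each side is covered at most once. Hence $\sum(m-1)\le2$, summed over the branches ending at the point. There are two cases.

*One branch, with $m=2$ or $3$.* If $m=3$, take the sector between the two curves. If $m=2$, take a sector between the curve and the real axis; the uncovered side of $x_*$ is then a gap. The function $z$ maps this sector or its mirror image conformally onto an upper half-neighbourhood of $x_*$. On the real axis, the inverse satisfies $\operatorname{Im}w(x)=\pm\pi\rho(t_*,x)$ with a fixed sign. So $G_{t_*}\pm w$ is real analytic at $x_*$. By Lemma 15 the point is regular.

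*Two branches, both with $m=2$.* Each traces an analytic curve $x=e_j(t)$ with $e_j'=w$ and $e_j''=-1/\alpha_j''$. It covers the left side if $\alpha_j''>0$ and the right side if $\alpha_j''<0$. So locally $\Omega$ is a disjoint union $\{x<e_-(t)\}\cup\{x>e_+(t)\}$, with $e_-$ strictly concave and $e_+$ strictly convex. This is a tacnode.

At a tacnode the gap is open just before and just after $t_*$. By Lemma 9(a) it is open at all times other than $t_*$, including 0 and 1. Its level is therefore a proper partial sum for both $\mu_0$ and $\mu_1$, and each such level carries at most one tacnode.

**Step 4: equation (1).** With $\beta=\alpha+w$, put
$$\mathcal Q(\alpha,w)=\prod_k(\alpha-\hat a_k)\prod_l(\beta-\hat b_l)\,\big(1-F(\alpha,\beta)\big).$$
This polynomial is monic of degree $p+q$ in $\alpha$. We show that $\mathcal Q=\mathcal P$.

By (6), for $t\in\mathcal T$ the polynomial $w\mapsto\mathcal Q(z-tw,w)$ splits into factors of degrees $p$ and $q$. The two leading coefficients of the second factor show that its roots $w_l(z)$ satisfy
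$$G_t(z)=\sum_{l=1}^qw_l(z)+\frac{qz-\sum_l\hat b_l}{1-t}.\tag8$$

By Step 3, each component of $\Omega$ has an arc of edges $x=e(t)$ with $e''\neq0$. There $G_t$ is not analytic. So by (8), the square-free part of $\mathcal Q$ has a multiple root $w(t)$ on the line $z=e(t)$. By continuity of the discriminant, this holds for all $t$ on the arc. On a subarc we may take $w(t)$ analytic.

The point $(e(t)-tw(t),w(t))$ is not constant, so for most $t$ it is a smooth point of the reduced curve. At such a point, a multiple root means $d\alpha+t\,dw=0$ along the curve, which gives $w(t)=e'(t)$. Thus $\mathcal Q$ vanishes on the branch traced by the arc, and hence on the whole component. Therefore $\mathcal P$ divides $\mathcal Q$.

For large $C$, the set $\{|f|>C\}$ lies in small disjoint neighbourhoods of the $p+q$ points $(0,\hat a_k)$ and $(1,\hat b_l)$, and it meets each of them. By properness, each piece covers $\mathbb H\cap\{|w|>C\}$. So $d\ge p+q$, and $\mathcal P=\mathcal Q$. ∎

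### Proof of Theorem 4

Work along a typical sequence. We may require in addition that (5) and the bounds from Lemmas 6 and 14 hold at the times $t_n$ of the theorem, with $t_n=t_*$ at an edge.

Build $\mathcal Q_n$ from $\Pi_n$ as $\mathcal Q$ was built from $\Pi$. Put $\epsilon_n=\|\mathcal Q_n-\mathcal Q\|$, in any norm on the coefficients. Every subsequential limit of $\mathcal Q_n$ equals $\mathcal P$, so $\epsilon_n\to0$.

**Step 1: linearization.** For $z\in\mathbb H$, the polynomial $\mathcal Q(z-tw,w)$ has no real root $w$, by Step 2 above. By Lemma 14, $\mathcal Q_n(z-tw,w)$ equals a product of factors of degrees $p$ and $q$, up to $O(n^{-0.95})$. The roots of the second factor satisfy (8) with $\operatorname{tr}R$ in place of $G_t$.

For large imaginary $z$, the second factor has its roots in the lower half-plane and the first has its roots in the upper half-plane. By continuity the same holds on any compact subset of $\mathbb H$, for large $n$. The sum of the roots in the lower half-plane is an analytic function of the coefficients. So Lemma 6 gives, locally uniformly in $\mathbb H$,
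$$G_{M_t}(z)-G_t(z)=\Lambda[\mathcal Q_n-\mathcal Q](z)+O(\epsilon_n^2+n^{-0.95}).\tag9$$
The linear term is found by implicit differentiation:
$$\Lambda[\dot{\mathcal Q}](z)=\sum_{\text{roots with }\operatorname{Im}w<0}\frac{\vartheta}{dz},\qquad \vartheta=\frac{\dot{\mathcal Q}\,dw}{\partial_\alpha\mathcal Q}.$$
Here $\vartheta$ is a meromorphic differential on the normalization of the curve $\mathcal Q=0$. It does not depend on $t$.

We claim that $\epsilon_n<n^{-0.9}$ for large $n$. Otherwise, pass to a subsequence on which $\epsilon_n\ge n^{-0.9}$ and $(\mathcal Q_n-\mathcal Q)/\epsilon_n\to\dot{\mathcal Q}\ne0$. The error in (9) is then $O(\epsilon_n^{1.05})$. We show that $\vartheta$ has no poles, and deduce a contradiction.

**Step 2: no poles at infinity.** The marginals of $\Pi_n-\Pi$ are $O(1/n)=o(\epsilon_n)$. So, in the variables $(\alpha,\beta)$, the polynomial $\dot{\mathcal Q}$ has degrees at most $p-2$ and $q-2$.

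The points at infinity are $(\hat a_k,\infty)$ and $(\infty,\hat b_l)$, with local coordinate $1/w$. There $|\partial_\alpha\mathcal Q|$ is of order $|w|^q$ and $|w|^p$ respectively. Hence $\vartheta=O(w^{-2})\,dw$ is regular.

**Step 3: no finite poles.** A finite pole can only lie over a singular point $(\alpha_0,w_0)$ of the curve, and such a point is real. The times $t_j=-\alpha_j'(w_0)\in(0,1)$ of the branches through it are distinct, because there is no tacnode.

Choose $t\in\mathcal T$ and put $z_0=\alpha_0+tw_0$. We require that $(t,z_0)$ is not a boundary point and that no other singular point lies over $z_0$. The boundary contains no line segment, so such $t$ are dense. All sheets over $z_0$ are then unramified, and $\Lambda$ continues meromorphically across $z_0$. Its pole has order at most some fixed $N$.

Both $G_t$ and $G_{M_t}$ continue analytically and boundedly to a fixed disc around $z_0$. Indeed, $Z_t'(\omega_t(z_0))\ne0$, and $Z_{M_t}\to Z_t$ uniformly near $\omega_t(z_0)$. This convergence is clear if $(t,z_0)\in\Omega$. In a gap it follows from Proposition 12.

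Apply Lemma 7 to
$$(z-z_0)^N\big(G_{M_t}-G_t-\Lambda[\mathcal Q_n-\mathcal Q]\big).$$
It shows that this function is $o(\epsilon_n)$ near $z_0$. Its first $N$ Taylor coefficients then show that $\Lambda[\dot{\mathcal Q}]$ has no pole at $z_0$.

On branch $j$ we have $dz/dw=t-t_j$ at $w_0$. So this branch enters $\Lambda$ exactly when $t_j>t$. Taking $t$ just below the largest $t_j$ shows that $\vartheta$ is regular on that branch. Lowering $t$ past the other $t_j$ one at a time shows that it is regular on every branch.

**Step 4: genus zero.** By Theorem 3(b) and Lemma 8, every boundary point is attached to a gap. By Lemma 9(a), every gap persists until time 0 or time 1. So the complement of $\Omega$ in the sphere is connected, and each component of $\Omega$ is simply connected.

Uniformize a component by $\mathbb H$. The proper map $f$ becomes a real rational function, and by reflection so does $\alpha$. Thus every irreducible component of $\mathcal Q=0$ is rational. The holomorphic differential $\vartheta$ must therefore vanish. Then $\mathcal Q$ divides $\dot{\mathcal Q}$, which is impossible by degree. This proves the claim.

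**Step 5: conclusion.** Now (9) gives $G_{M_{t_n}}-G_{t_n}=O(n^{-0.9})$ locally uniformly in $\mathbb H$. As in the proof of (5), Lemma 7 gives $g_{M_{t_n}}-g_{t_n}=O(n^{-0.8})$ near $\omega_*$.

Combine this with (5). The initial subsequence was arbitrary, so the deterministic difference $\bar g_{n,t_n}-g_{t_n}$ is $o(n^{-3/4})$ near $\omega_*$ along the full sequence. We may therefore use $Z_{t_n}$ in place of $\bar Z_{n,t_n}$ in the proof of Theorem 2.

At an edge, its critical value is $x_*$. At a cusp, Lemma 8(b) shows that at its inflection point it has slope $\pm(t_n-t_*)/s+O(1/n)$ and value $x_*+v_*(t_n-t_*)+O(1/n)$. These are the hypotheses of Lemma 13. ∎

### Proof of the Corollary

Hypothesis (H) holds. By [DKV, Theorem 2.1], the support is one interval between the critical times, so there is no tacnode. The same theorem gives $\pi\rho=|\operatorname{Im}\xi|$ for a root $\xi$ of an explicit quartic. By continuity this remains true at $t=t_c$, where the quartic is
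$$\xi^4-\frac{2x}s\xi^3+\frac{x^2}{s^2}\xi^2-\frac1{s^2}\Big(1-\frac{2b^2t}{1-t}\Big)x\xi-\frac{b^2x^2}{t^2(1-t)^4}=0.$$
Hence $\rho(t_c,0)=0$. By Lemma 9(a), $0$ lies in the support at time $t_c$. So $(t_c,0)$ is a regular boundary point, and by symmetry it is a cusp.

As $x\to0$, one root is $O(x)$ and the other three satisfy $\xi^3\sim s^{-2}\big(1-2b^2t/(1-t)\big)x$. The equation for $t_c$ gives $|1-2b^2t/(1-t)|=\sqrt{1-4a^2b^2}$. Thus $c^3=s^{-2}\sqrt{1-4a^2b^2}$, and Theorem 4 with $\theta=0$ gives the result. ∎
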